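\documentclass[onecolumn]{article}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{clm}{Claim}
\newtheorem{fact}{Fact}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\n}{\mathbf{n}}

\begin{document}
\title{\Large \bf Acyclic Edge Coloring of Graphs with $\Delta+O(\Delta^{27/28})$ colors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A proper edge coloring is \emph{acyclic} if every cycle receives at least three colors. The \emph{acyclic chromatic index} $a'(G)$ is the least number of colors in such a coloring of $G$. Fiam\v{c}\'{\i}k, and independently Alon, Sudakov and Zaks, conjectured that $a'(G)\le\Delta+2$ for every graph of maximum degree $\Delta$. The best general bound in the literature is about $3.142\Delta$. We prove that $a'(G)\le\Delta+O(\Delta^{27/28})$ for every graph, so the conjecture holds asymptotically with a power saving in the error term. More generally, for $C\Delta^{-1/28}\le\delta\le1$ we find an acyclic edge coloring with $(1+\delta)\Delta$ colors whose bichromatic paths all have length $O(\delta^{-1}\log\Delta)$. For every regular graph this length is optimal up to the logarithmic factor.
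\end{abstract}

\section{Introduction}

Graphs in this paper are finite and have no loops or parallel edges. An edge coloring is \emph{proper} if edges with a common end get different colors. A path or cycle is \emph{bichromatic} if at most two colors appear on it, and a proper edge coloring without bichromatic cycles is \emph{acyclic}. The \emph{acyclic chromatic index} $a'(G)$ is the least number of colors in an acyclic edge coloring of $G$. It is at least the maximum degree $\Delta=\Delta(G)$.

The central problem on this parameter is the conjecture of Fiam\v{c}\'{\i}k \cite{Fi} and of Alon, Sudakov and Zaks \cite{ASZ} that $a'(G)\le\Delta+2$, just one more than Vizing's bound for proper colorings. Alon, McDiarmid and Reed \cite{AMR} showed that $a'(G)=O(\Delta)$. The coefficient of $\Delta$ was lowered to $16$ by Molloy and Reed \cite{MR1}, to $9.62$ by Ndreca, Procacci and Scoppola \cite{NPS}, to $4$ by Esperet and Parreau \cite{EP}, to $3.74$ by Giotis et al.\ \cite{GKPT}, to $3.569$ by Fialho, de Lima and Procacci \cite{FLP}, and recently to $3.142$ by Kirousis, Livieratos and Singh \cite{KLS}. A preprint of Shen \cite{Sh} states the bound $\Delta+o(\Delta)$. Its argument uses the inequality $a'(G_1\cup G_2)\le a'(G_1)+a'(G_2)$, which fails when two matchings form a cycle.

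More is known for restricted classes. Basavaraju and Chandran \cite{BC} proved the conjecture for connected graphs with $\Delta\le4$ that are not $4$-regular, and the $4$-regular case was completed by Wang, Ma, Shu and Wang \cite{WMSW}. The conjecture also holds when the girth is at least a large constant times $\Delta\log\Delta$ \cite{ASZ}. Bernshteyn \cite{Be} obtained $3\Delta+o(\Delta)$ for graphs that exclude a fixed bipartite subgraph. The result closest to ours is that of Cai, Perarnau, Reed and Watts \cite{CPRW}: if the girth is large in terms of $\delta$, then $(1+\delta)\Delta+O(1)$ colors suffice.

\medskip
\noindent\textbf{Our Result:} We need no assumption on the graph, and we allow $\delta$ to be polynomially small.

\begin{thm}\label{thm:main}
There is a constant $C$ with the following property. Let $G$ be a graph with maximum degree $\Delta\ge1$ and let $C\Delta^{-1/28}\le\delta\le1$. Then $G$ has an acyclic edge coloring with at most $(1+\delta)\Delta$ colors in which every bichromatic path has at most $C\delta^{-1}\ln\Delta$ edges.
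\end{thm}

\begin{cor}\label{cor:main}
Every graph $G$ with maximum degree $\Delta$ satisfies $a'(G)\le\Delta+O(\Delta^{27/28})$.
\end{cor}
\begin{proof}
If $\Delta\ge C^{28}$, take $\delta=C\Delta^{-1/28}$. Otherwise $a'(G)$ is bounded by a constant \cite{AMR}.
\end{proof}

\noindent\textbf{Remark:} If a $\Delta$-regular graph on $n$ vertices is acyclically colored with at most $(1+\delta)\Delta$ colors, then its two largest color classes form a linear forest with at least $n/(1+\delta)$ edges. One of its paths has at least $1/\delta$ edges. So the path length in Theorem~\ref{thm:main} is optimal up to a factor $O(\log\Delta)$. We have not optimized the exponent $27/28$, and the exact bound $\Delta+2$ remains open.

\section{Preliminaries}

We first describe the plan informally. Long bichromatic cycles can be destroyed by recoloring a few random edges, as in \cite{ASZ}, so the main task is to avoid short ones. A random greedy coloring of a dense graph gets stuck because all colors run out together: when each color is missing at only an $\eps$-fraction of the vertices, a typical choice closes about $1/\eps$ bichromatic cycles. In Step 1 we treat special graphs in which the colors can be made to run out one after another, and there $1/\eps$ is replaced by $\ln(1/\eps)$. In Step 2 we cut an arbitrary bipartite graph into such graphs, so that every short bichromatic cycle is confined to one of them. Steps 3 and 4 pass to general graphs and color the edges left over.

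Several ingredients come from elsewhere. Lemma~\ref{lem:prime} adapts the classical coloring of $K_p$ by sums modulo a prime (see \cite{AMR,ASZ}). Rescaled weights and equalizing coins are standard in the semi-random method of Johansson, Kahn and others (see \cite{MR2}). Coloring one star at a time, and the martingale form of the rescaling, follow work on online edge coloring \cite{CPW,BSVW1,BSVW2}. Staggering the colors is analogous to spatial coupling in coding theory \cite{KRU}.

\medskip
\noindent\textbf{Parameters:} The hypothesis of Theorem~\ref{thm:main} forces $\Delta\ge C^{28}$, so we may assume that $\Delta$ is large. All implicit constants are absolute. Put
\[
N=\lfloor\Delta^{1/28}\rfloor,\quad \eps=1/N,\quad L=N\lceil3\ln\Delta\rceil,\quad R=N^5,\quad m=21L^3 .
\]
By Bertrand's postulate, choose primes $p_0\in(L,2L]$, $q\in(5L^2,10L^2]$ and $p\in(N^{9.25},2N^{9.25}]$. Put
\[
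k=\left\lceil\frac{(1+4\eps)\Delta}{p\,p_0\,m\,q\,R}\right\rceil,\qquad D=Rk,\qquad Q=p_0mqD .
\]
Then $k=\Theta(N^{7.75}/\ln^6N)$, and hence
\begin{equation}\label{eq:par}
N^{12.5}\le D\le N^{13},\qquad (1+\eps)\Delta/p\le(1-2\eps)Q,\qquad pQ\le(1+5\eps)\Delta .
\end{equation}
We also use
\[
\nu=\frac{N}{3D},\qquad \mu=\frac{2N^2}{D},\qquad g=40N^7,\qquad \theta=kD\mu^2=4\eps .
\]
Note that $D\mu\ge1$, so $k\mu\le\theta$. A probability is \emph{negligible} if it is at most $\exp(-N^{\Omega(1)})$. A sum of $\Delta^{O(1)}$ negligible probabilities is negligible.

We use the following standard tools.

\begin{fact}[Freedman \cite{Fr}]\label{fact:fr}
Suppose that a martingale starts at $0$, has increments at most $M$, and has conditional variances whose sum is always at most $V$. Then it ever reaches $\lambda>0$ with probability at most $\exp(-\lambda^2/(2V+2M\lambda))$.
\end{fact}

\begin{fact}[Chernoff bound]\label{fact:ch}
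If $X$ is a sum of independent variables with values in $[0,M]$ and $\E X\le x$, then $\Pr(X\ge x+\lambda)\le\exp(-\lambda^2/(2M(x+\lambda)))$ for $\lambda>0$. The same bound holds for $X=\sum c_iX_i$, where $0\le c_i\le M$ and the $X_i$ are indicators such that $\E\prod_{i\in S}X_i\le\prod_{i\in S}\E X_i$ for all $S$.
\end{fact}

The second form goes back to \cite{PS}. It holds because, on expanding $\prod(1+(e^{tc_i}-1)X_i)$ for $t>0$, one sees that $\E e^{tX}$ is at most its value for independent indicators.

\begin{fact}[Local Lemma, see \cite{MR2}]\label{fact:lll}
Consider finitely many bad events, each event $A$ being determined by a nonempty set $S_A$ from a family of independent variables. With positive probability no bad event occurs, provided one of the following holds.
\begin{enumerate}
\item[(i)] Each event has probability at most $x$ and shares variables with at most $1/(4x)$ events, itself included.
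\item[(ii)] There are numbers $\tau(e)\in(0,1]$ such that every variable $e$ satisfies $\sum_{A:\,e\in S_A}x_A\le\tau(e)/2$, where $x_A=\Pr(A)\exp(\sum_{e'\in S_A}\tau(e'))$.
\end{enumerate}
\end{fact}

Part (ii) is the general Local Lemma applied with the numbers $x_A$, using $1-x\ge e^{-2x}$ for $0\le x\le1/2$.

\medskip
\noindent\textbf{Good Coloring:} A path or cycle is \emph{short} if it has at most $2L$ edges. A \emph{good coloring} is a proper partial edge coloring with no short bichromatic cycle.

\medskip
\noindent\textbf{Path Ends:} In a proper partial coloring, let $\alpha\ne\beta$ be colors and let $v$ be a vertex that \emph{misses} $\alpha$, that is, has no edge of color $\alpha$. The maximal path through $v$ in the colors $\alpha,\beta$ starts at $v$. If its number of edges is even (possibly zero), we denote its other end by $\sigma_{\alpha\beta}(v)$. In all other cases $\sigma_{\alpha\beta}(v)$ is undefined. Reversing the path gives the following.

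\begin{fact}\label{fact:inj}
If $\sigma_{\alpha\beta}(v)=v'$, then $v'$ misses $\beta$ and $\sigma_{\beta\alpha}(v')=v$. In particular $\sigma_{\alpha\beta}$ is injective.
\end{fact}

\noindent\textbf{Piece:} Given a labeling of the vertices, the \emph{piece} $\{x,x'\}$ is the subgraph formed by the edges whose ends have labels $x$ and $x'$. We allow $x=x'$.

\begin{lem}\label{lem:prime}
Let $r>L$ be a prime, label the vertices of a graph by elements of $\Z_r$, and take disjoint palettes $S_a$, $a\in\Z_r$. If each piece $\{x,x'\}$ is given a good coloring from $S_{x+x'}$, then the union of these colorings is good.
\end{lem}
\begin{proof}
Adjacent edges with colors from the same palette lie in the same piece. So the union is proper, and a bichromatic cycle that uses only one palette lies in one piece. If a bichromatic cycle uses $S_a$ and $S_{a'}$ with $a\neq a'$, then the labels of every second vertex form a progression with difference $\pm(a-a')$. Its length is therefore a multiple of $2r$.
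\end{proof}

For $0\le y<m$ let $\n_y=(\cos(2\pi y/m),\sin(2\pi y/m),0)$.

\begin{lem}\label{lem:sphere}
There are a set $\Sigma$ of $kq$ unit vectors in $\mathbb{R}^3$ and maps $h_y:\Sigma\to\{0,\dots,q-1\}$, for $y=0,\dots,m-1$, such that each $h_y$ takes each value exactly $k$ times and
\[
\left|h_y(\s)-\tfrac q2\bigl(1+\langle\s,\n_y\rangle\bigr)\right|\le2\qquad\text{for all }\s\in\Sigma .
\]
\end{lem}
\begin{proof}
Choose the vectors independently and uniformly from the sphere. By Archimedes' theorem on spherical zones, for each $y$ the $kq$ numbers $\frac q2(1+\langle\s,\n_y\rangle)$ are uniform on $[0,q]$. By Fact~\ref{fact:fr}, except with negligible probability, for all $y$ and all integers $0\le i\le q$ the count of these numbers below $i$ differs from $ik$ by less than $k$. Fix such an outcome. Let $h_y$ be $0$ on the vectors giving the $k$ smallest numbers, $1$ on the next $k$, and so on. If $h_y(\s)=i$, then the number given by $\s$ lies in $[i-1,i+2]$.
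\end{proof}

The next lemma will color all edges at one vertex simultaneously. Its rows stand for edges and its columns for colors.

\medskip
\noindent\textbf{Admissible Array:} An \emph{array} has at most $D$ rows and has $D$ ordered columns. Some of its positions are \emph{cells}, and each cell $j$ has a weight $w(j)>0$. Some unordered pairs of cells \emph{conflict}; conflicting cells lie in different rows and different columns. Let $\Gamma(j)$ be the set of cells in earlier columns that conflict with $j$, and let $Z(j)$ be its total weight. The array is \emph{admissible} if:
\begin{enumerate}
\item[(A1)] every row and every column has total weight at most $1-\eps$;
\item[(A2)] every cell $j$ conflicts with at most one cell of each column, and satisfies $Z(j)\le\ln N$ and $w(j)e^{Z(j)}\le\nu$;
\item[(A3)] every cell conflicts with at most $g$ cells of each row, and for any two cells in different rows, at most $g$ cells conflict with both.
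\end{enumerate}

\begin{lem}\label{lem:array}
In an admissible array there is a random set $M$ of cells, no two of which conflict or share a row or a column, such that:
\begin{enumerate}
\item[(i)] $\Pr(j\in M)\le w(j)$ for every cell $j$;
\item[(ii)] a row of total weight $x$ meets $M$ with probability at least $x-\eps$;
\item[(iii)] $\Pr(S\subseteq M)\le\mu^{|S|}$ for every set $S$ of cells.
\end{enumerate}
\end{lem}
\begin{proof}
We keep a number $A(v)$ for each row $v$ and a number $B(j)$ for each cell $j$, all initially $1$. The \emph{current weight} of a cell $j$ in row $v$ is $w^*(j)=w(j)A(v)B(j)$. In step $t=1,\dots,D$ we pick at most one cell of column $t$, each with probability equal to its current weight, and put it in $M$. The values $w^*(j)$ and $B(j)$ in this column are frozen from now on. Then we update as follows.
\begin{itemize}
\item For each row $v$, let $a$ be the probability that this step picks a cell of row $v$. If it does, set $A(v)=0$. Otherwise divide $A(v)$ by $1-a$.
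\item For each cell $j$ of a later column, let $b$ be the probability that this step picks a cell conflicting with $j$. If it does, set $B(j)=0$. Otherwise divide $B(j)$ by $1-b$.
\end{itemize}
Thus no two picked cells conflict or share a row or a column. For every column, every row and every cell $j$, respectively, we monitor the sums
\[
S_1=\sum_{i\text{ in the column}}w^*(i),\qquad S_2=\sum_{i\text{ in the row}}w(i)B(i),\qquad S_3=\sum_{i\in\Gamma(j)}w^*(i).
\]
We \emph{abort}, freezing all values and picking no more cells, as soon as some $S_1$ or $S_2$ exceeds $1-\eps/2$, or some $S_3$ exceeds $Z(j)+1$. In particular, the probabilities used in a step add up to at most $1$.

We first show by induction that at all times
\begin{equation}\label{eq:cap}
A(v)\le2N,\qquad w(j)B(j)\le3\nu,\qquad\text{and so}\qquad w^*(j)\le\mu .
\end{equation}
This holds initially. Consider a step that is carried out; by induction all the numbers $a,b$ so far are at most $\mu$. While $A(v)$ stays nonzero, each step decreases $1/A(v)$ by $w(i)B(i)$, where $i$ is the cell of row $v$ in the column being treated, if there is one. These are distinct frozen terms of $S_2$, so $1/A(v)\ge\eps/2$ after the step. Likewise the nonzero numbers $b$ used so far for $j$ are distinct frozen terms of $S_3$, so their sum is at most $Z(j)+1$. As $(1-b)^{-1}\le e^{b+b^2}$, we get $B(j)\le\exp(Z(j)+1+D\mu^2)\le3e^{Z(j)}$. With (A2) this proves \eqref{eq:cap}.

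Each $B(j)$ is a martingale. A picked cell cannot both lie in the row of $j$ and conflict with $j$. So a step multiplies an unfrozen $w^*(j)$, in conditional expectation, by
\begin{equation}\label{eq:drift}
\frac{1-a-b}{(1-a)(1-b)}\in[1-2\mu^2,1].
\end{equation}
Hence all monitored sums are supermartingales.

Next we show that aborting has negligible probability. Fix a monitored sum $S$. A step multiplies each unfrozen term by a factor in $[1,2]$ known in advance, and then sets it to zero with probability at most $2\mu$. Let $K$ be the total amount set to zero. With expectations conditional on the earlier steps, the increase of $S$ is at most $\E K-K$. Also $\E K\le4\mu S=O(\mu\ln N)$, and the variance of $K$ is at most $(\max K)\,\E K$.

For $S_1$ we have $K\le4\mu$ by (A2), and for $S_2$ we have $K\le6g\nu$ by (A3). In both cases the variances add up to $O(D\mu(\mu+g\nu))=O(N^{10}/D)=O(N^{-2.5})$. By Fact~\ref{fact:fr}, an increase of $\eps/2$ has negligible probability.

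For $S_3$ write $K=K'+K''$, where $K''=K$ if the picked cell lies in the row of $j$ and $K''=0$ otherwise. By (A3) there are at most $Dg$ conflicts between $\Gamma(j)$ and the row of $j$. So the sum of $\E K''$ over all steps is at most $2\mu^2Dg=O(N^{-1.5})$. A cell picked in any other row shares its row with at most $g$ cells of $\Gamma(j)$ and conflicts with at most $g$ of them. Thus $K'\le4g\mu$, and the variances of $K'$ add up to $O(Dg\mu^2\ln N)=O(N^{-1.5}\ln N)$. Fact~\ref{fact:fr}, applied to the increments $\E K'-K'$, shows that an increase of $S_3$ by $1$ has negligible probability.

Finally, $\Pr(j\in M)$ is the expectation of the frozen value of $w^*(j)$, counted as zero if we abort before reaching $j$. So \eqref{eq:drift} gives (i), and together with \eqref{eq:cap} it gives
\[
\Pr(j\in M)\ge(1-2D\mu^2)\,w(j)-\mu\Pr(\text{abort}).
\]
Summing over a row proves (ii). Every pick has conditional probability at most $\mu$, which proves (iii).
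\end{proof}

\noindent\textbf{Local Procedure:} Our coloring procedures use an independent source of randomness at each vertex. A procedure is \emph{local} if its outcome on each edge is determined by the input and the sources within distance $O(LRN)=O(N^7\ln N)$ of that edge. It is \emph{efficient} if it is local, always produces a good coloring, and leaves each edge uncolored with probability $O(\eps)$.

\section{Proof of Theorem 1}

\subsection*{Step 1: Sliding graphs}

A \emph{sliding graph} is a bipartite graph with parts $U$ and $W$ in which each $u\in U$ has a \emph{time} $t(u)$, such that:
\begin{itemize}
\item all times lie in a set of $RN$ consecutive integers;
\item every vertex of $U$ has degree at most $D$;
\item every vertex of $W$ has at most $k$ neighbors of each time.
\end{itemize}
Let $P_j$, $j\in\Z$, be disjoint sets of $k$ colors. The \emph{window} of time $t$ is the set $I_t=P_t\cup\dots\cup P_{t+R-1}$, which has $D$ colors.

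\begin{clm}\label{clm:slide}
There is an efficient procedure for sliding graphs that uses only colors from $I_{t(u)}$ on the edges at each $u\in U$.
\end{clm}

We describe the procedure, establish two claims about it, and then prove Claim~\ref{clm:slide}. It has one round for each integer $t$, starting $R$ rounds before the first time and ending at the last time. Colors that lie in no window $I_{t(u)}$ are ignored. A pair $(v,\alpha)$, with $v\in W$ and $\alpha$ a color, may be \emph{free}. Initially all pairs are free, and $v$ will miss $\alpha$ as long as $(v,\alpha)$ is free. Let $\gamma=(1-3\eps)/D$, and for $\alpha\in P_j$ put
\[
f_t(\alpha)=3\eps+(j-t+1)k\gamma\qquad(j-R+1\le t\le j+1).
\]
This equals $1$ in the first round whose window contains $\alpha$. Round $t$ is as follows.

\begin{enumerate}
\item Each $u$ of time $t$ forms an array. Its rows are the neighbors of $u$. Its columns are the colors of $I_t$, with those of $P_t$ first, then those of $P_{t+1}$, and so on. Its cells are the free pairs $(v,\alpha)$, with weights $\gamma/f_t(\alpha)$. Cells $(v,\alpha)$ and $(v',\beta)$ in different rows and columns conflict if $\sigma_{\alpha\beta}(v)=v'$ and the corresponding path is short.
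\item If its array is admissible, $u$ draws a set $M_u$ by Lemma~\ref{lem:array}, independently of the other vertices. Otherwise $M_u=\emptyset$. If $(v,\alpha)\in M_u$, we say that $u$ \emph{proposes} $\alpha$ for $uv$. The edge receives this color unless $(v,\alpha)$ also lies in some other $M_{u'}$.
\item Pairs lying in some $M_u$ cease to be free. Every other free pair $(v,\alpha)$ with $\alpha\in I_t$ tosses an independent coin to decide whether it stays free. The bias is chosen so that, given the state at the start of the round, the overall probability of staying free is exactly $1-k\gamma/f_t(\alpha)=f_{t+1}(\alpha)/f_t(\alpha)$.
\end{enumerate}
Such a bias exists, since by Lemma~\ref{lem:array}(i) the pair lies in some $M_u$ with probability at most $k\gamma/f_t(\alpha)$. The coloring is proper throughout. After the last round we \emph{clean up}: on every short bichromatic cycle, we uncolor the edges at those of its vertices in $U$ whose time is largest. The result is a good coloring. The procedure is local, since there are $O(RN)$ rounds and each round, like the clean-up, looks only to distance $O(L)$.

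\begin{clm}\label{clm:a1}
The array of a given vertex $u$ always satisfies (A2), and satisfies (A1) except with negligible probability. Each of its rows has expected weight $1-3\eps$.
\end{clm}
\begin{proof}
Let $t=t(u)$. A cell $(v,\alpha)$ with $\alpha\in P_j$ conflicts with at most one cell of each column. Hence
\[
Z(v,\alpha)\le\sum_{i=1}^{j-t+1}\frac{k\gamma}{3\eps+ik\gamma}\le\ln\frac{f_t(\alpha)}{3\eps}\le\ln N ,
\]
and $w(v,\alpha)e^{Z(v,\alpha)}\le\gamma/(3\eps)\le\nu$. This is (A2).

The pair $(v,\alpha)$ is free at the start of round $t$ with probability $f_t(\alpha)$. So each row has expected weight $D\gamma=1-3\eps$, and each column has at most this expected weight. Now let $S$ be a set of pairs that all have the same vertex, or all have the same color. Condition on the state at the start of a round in which they are all free. Each $M_{u'}$ contains at most one of them. Writing $x_{u',i}=\Pr(i\in M_{u'})$, the probability that none of them lies in any $M_{u'}$ is
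\[
\prod_{u'}\Bigl(1-\sum_{i\in S}x_{u',i}\Bigr)\le\prod_{i\in S}\prod_{u'}(1-x_{u',i}).
\]
The coins are independent. By induction on the rounds, the probability that all pairs of $S$ are free is thus at most the product of their individual probabilities. By Fact~\ref{fact:ch}, a given row or column violates (A1) with probability $\exp(-\Omega(\eps^2/\nu))$, which is negligible.
\end{proof}

\noindent\textbf{Passage:} Fix a round, condition on the state at its start, and let $\sigma$ refer to that state. An \emph{$(\alpha,\beta)$-passage} from $z\in W$ to $z'\in W$ is a path $z,u,y$ such that, in this round, $u$ proposes $\beta$ for $uz$ and $\alpha$ for $uy$, and $\sigma_{\alpha\beta}(y)=z'$. Given $z$, there are at most $k$ choices for $u$ and then at most $D$ for $y$. Given $z'$, the vertex $y$ is determined, by Fact~\ref{fact:inj}. By Lemma~\ref{lem:array}(iii) and independence, any $n$ specified distinct proposals are all made with probability at most $\mu^n$.

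A vertex of $U$ receives colors only in its own round. So, for $v\in W$, once $\sigma_{\alpha\beta}(v)$ is undefined it remains undefined in all later rounds. If it is still defined at the end of a round, then its new value is reached from its old value by a sequence of $(\alpha,\beta)$-passages, all of whose proposals were accepted.

\begin{clm}\label{clm:a3}
The array of a given vertex satisfies (A3) except with negligible probability.
\end{clm}
\begin{proof}
Let the vertex have time $t$. Fix two of its neighbors $v\ne v'$ and colors $\alpha,\alpha'\in I_t$, possibly equal. Say that $\beta\in I_t\setminus\{\alpha,\alpha'\}$ \emph{meets} in a round if $\sigma_{\alpha\beta}(v)$ and $\sigma_{\alpha'\beta}(v')$ are distinct at its start, and are defined and equal at its end. Initially these vertices are $v$ and $v'$. So if a cell of column $\beta$ conflicts with both $(v,\alpha)$ and $(v',\alpha')$, then $\beta$ meets in an earlier round. The window of that round contains $\beta$, so it is one of the $R$ rounds before $t$. Put $n=40N^2$, so that $g=nR$. We show that in any one round, $n$ colors meet only with negligible probability.

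Condition on the state at the start of the round. If $\beta$ meets, there is a sequence of $(\alpha,\beta)$-passages along vertices $z_0,\dots,z_i$ and a sequence of $(\alpha',\beta)$-passages along vertices $z'_0,\dots,z'_{i'}$, where $z_0\ne z'_0$ are known and $z_i=z'_{i'}$. By stopping the first sequence as soon as it hits the second, we may assume that there are no other repetitions among these vertices. Call this a \emph{witness} for $\beta$. It has $i+i'\ge1$ passages, and their proposals of the color $\beta$ are distinct.

Fix $n$ colors $\beta$. To bound the probability that they all meet, we sum $\mu^{\text{number of distinct proposals}}$ over all systems of witnesses whose proposals together form a proper partial coloring. We specify such a system color by color and passage by passage, charging a factor $\mu$ for each proposal that has not been specified before. In each passage the proposal of $\beta$ is new, while that of $\alpha$ or $\alpha'$ may not be.

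Fix $i$ and $i'$ for the current color. By symmetry suppose that $i\ge1$, and specify the primed sequence first. In any passage except the last, there are at most $k$ choices for the middle vertex $u$. If the edge of color $\alpha$ (respectively $\alpha'$) at $u$ has already been specified, then $y$ is forced. Otherwise there are at most $D$ choices for $y$, each charged $\mu$. The passage therefore contributes a factor of at most $k\mu\max(1,D\mu)=\theta$.

The last passage must end at $z'_{i'}$, so its vertex $y$ is determined. If an edge of color $\alpha$ at $y$ has already been specified, then $u$ is forced and the factor is at most $\mu$. Otherwise the factor is at most $k\mu^2\le\mu$. Hence each color contributes at most
\[
\mu\sum_{i+i'\ge1}\theta^{\,i+i'-1}\le3\mu ,
\]
whatever was specified for the earlier colors. The probability that at least $n$ colors meet is at most
\[
\binom Dn(3\mu)^n\le(6eN^2/n)^n\le2^{-n}.
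\]

To count the cells of row $v'$ that conflict with $(v,\alpha)$, use the same argument with the constant vertex $v'$ in place of $\sigma_{\alpha'\beta}(v')$, so that $i'=0$. A union bound over the rounds and over $v,v',\alpha,\alpha'$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:slide}]
It remains to show that a given edge $uv$ ends up uncolored with probability $O(\eps)$. The row $v$ in the array of $u$ always has weight at most $D\nu\le N$. So by Claims~\ref{clm:a1} and~\ref{clm:a3} and Lemma~\ref{lem:array}(ii), $u$ proposes a color for $uv$ with probability at least $1-5\eps$.

Condition on the state at the start of round $t(u)$ and on $M_u$, and suppose that $(v,\alpha)\in M_u$. This pair lies in another $M_{u'}$ with probability at most $k\mu\le\theta$.

Suppose instead that $uv$ is uncolored in the clean-up because of a short cycle in the colors $\alpha$ and $\beta$. Then $M_u$ contains a cell $(v',\beta)$, and the whole cycle is colored by the end of this round. Starting at $v$ and moving away from $u$, it runs to $\sigma_{\alpha\beta}(v)$ and then reaches $v'$ by $i\ge0$ passages through distinct vertices other than $u$. We have $i\ge1$, since $(v,\alpha)$ and $(v',\beta)$ do not conflict. The end of the last passage is prescribed, so for a given $\beta$ the probability of all this is at most $\sum_{i\ge1}\theta^{\,i-1}k\mu^2\le2k\mu^2$. Summing over the at most $D$ colors $\beta$ gives $2\theta$. Since $\theta=4\eps$, the claim follows.
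\end{proof}

\subsection*{Step 2: Cutting a bipartite graph into sliding graphs}

\begin{clm}\label{clm:bip}
There is an efficient procedure with $mqD$ colors for bipartite graphs, with given parts $U$ and $W$, of maximum degree at most $(1-\eps)mqD$.
\end{clm}
\begin{proof}
Take $\Sigma$ and $h_y$ from Lemma~\ref{lem:sphere}. The colors are the pairs $(a,\s)$ with $a\in\{0,\dots,mR-1\}$ and $\s\in\Sigma$; there are $mqD$ of them. As $N$ divides $m$, we can split $\{0,\dots,mR-1\}$ into \emph{segments} of $RN$ consecutive integers. Independently and uniformly, give each $u\in U$ and each $v\in W$ a label
\[
(\xi_u,\zeta_u)\in\{0,\dots,mR-1\}\times\Z_q,\qquad (y_v,\eta_v)\in\{0,\dots,m-1\}\times\Z_q .
\]
Define the \emph{time} $t\in\{0,\dots,mR-1\}$, the \emph{carry} $b\in\{0,1\}$ and the \emph{level} $h\in\{0,\dots,q-1\}$ of an edge $uv$ by
\begin{equation}\label{eq:tbh}
\xi_u+t=R(y_v+mb),\qquad \eta_v-\zeta_u\equiv h+5Lb\pmod q .
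\end{equation}
Given the label of $v$, the pairs $(t,h)$ of the edges at $v$ are independent and uniform.

Discard the edge $uv$, leaving it uncolored, in each of three cases: the integers $t,\dots,t+R-1$ do not all lie in one segment; $u$ has more than $D$ neighbors with the label of $v$; or $v$ has more than $k$ edges with the time and level of $uv$. The first case has probability at most $\eps$. In the other two, the number of other edges being counted has mean at most $(1-\eps)D$ and $(1-\eps)k$, respectively. So these cases have negligible probability, by Fact~\ref{fact:ch}.

Group the remaining edges $uv$ into \emph{blocks} according to the label $(y,\eta)$ of $v$, the level $h$, and the segment containing the time. Within a block the time of $uv$ depends only on $u$, so each block is a sliding graph. Color it by Claim~\ref{clm:slide}, using
\[
P_a=\{(a,\s):h_y(\s)=h\}.
\]
By the first discarding rule, only colors with $a$ in the segment of the block appear on its edges. The whole procedure is local, and each edge is uncolored with probability $O(\eps)$. We must show that the union of the colorings is good.

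If $uv$ has color $(a,\s)$ and carry $b$, then \eqref{eq:tbh} gives
\begin{equation}\label{eq:rule}
\left\lfloor\frac{\xi_u+a}{R}\right\rfloor=y_v+mb,\qquad \eta_v-\zeta_u\equiv h_{y_v}(\s)+5Lb\pmod q .
\end{equation}
So the color of an edge and the label of either end determine its block. Hence the union is proper. It now suffices to show that \emph{every short bichromatic cycle lies in one block}.

Let $v_0u_1v_1\dots u_\ell v_\ell$ be such a cycle, where $v_\ell=v_0\in W$ and $\ell\le L$. Let the edges $u_jv_j$ have color $(a,\s)$ and carries $b_j$, and let the edges $u_jv_{j-1}$ have color $(a',\s')$ and carries $b'_j$. Reversing the cycle if necessary, assume that $a\ge a'$. Write $(y_j,\eta_j)$ for the label of $v_j$, and put
\[
d_j=y_j-y_{j-1}+m(b_j-b'_j)=\left\lfloor\frac{\xi_{u_j}+a}{R}\right\rfloor-\left\lfloor\frac{\xi_{u_j}+a'}{R}\right\rfloor .
\]
The integers $d_j$ are nonnegative and any two differ by at most $1$. Also $d_j\le m-1$, since $Rd_j$ is a difference of two times. Their sum is $m\omega$, where $\omega=\sum_j(b_j-b'_j)$, and so $0\le\omega\le\ell-1$. By \eqref{eq:rule},
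\begin{equation}\label{eq:eta}
\eta_j-\eta_{j-1}\equiv h_{y_j}(\s)-h_{y_{j-1}}(\s')+5L(b_j-b'_j)\pmod q .
\end{equation}
Summing around the cycle, we obtain
\begin{equation}\label{eq:hol}
5L\omega+H\equiv0\pmod q,\qquad\text{where}\quad H=\sum_{j=1}^{\ell}\bigl(h_{y_j}(\s)-h_{y_j}(\s')\bigr).
\end{equation}

\medskip
\noindent\textbf{case 1: $1\le\omega\le\ell-1$.} Let $z_j=e^{2\pi iy_j/m}$ and $\phi=e^{2\pi i\omega/\ell}$. Each $d_j$ is within $1$ of the average $m\omega/\ell$, so $|z_j-\phi z_{j-1}|\le2\pi/m$. Summing over $j$ gives $|1-\phi|\,|\sum_jz_j|\le2\pi\ell/m$. Since $|1-\phi|\ge2\sin(\pi/\ell)\ge4/\ell$, we get
\[
\Bigl|\sum_{j=1}^{\ell}\n_{y_j}\Bigr|=\Bigl|\sum_{j=1}^{\ell}z_j\Bigr|\le\frac{2L^2}{m}.
\]
Lemma~\ref{lem:sphere} now yields
\[
|H|\le4\ell+\frac q2\Bigl|\Bigl\langle\s-\s',\sum_{j=1}^{\ell}\n_{y_j}\Bigr\rangle\Bigr|\le4L+\frac{2qL^2}{m}<5L .
\]
Thus $0<5L\omega+H<5L(\omega+1)\le5L^2<q$, which contradicts \eqref{eq:hol}.

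\medskip
\noindent\textbf{case 2: $\omega=0$.} Then every $d_j$ is zero. So $b_j=b'_j$, and all $y_j$ have a common value $y$. The two edges at $u_j$ have the same time, so $a$ and $a'$ lie in the same segment. By \eqref{eq:hol}, the prime $q>\ell$ divides $\ell(h_y(\s)-h_y(\s'))$. Hence $h_y(\s)=h_y(\s')$, and all edges of the cycle have the same level. By \eqref{eq:eta} all $\eta_j$ are equal. So the cycle lies in one block.
\end{proof}

\subsection*{Step 3: Coloring almost all edges of $G$}

\begin{clm}\label{clm:gen}
There is an efficient procedure with $Q$ colors for graphs of maximum degree at most $(1-2\eps)Q$.
\end{clm}
\begin{proof}
Label the vertices independently and uniformly by elements of $\Z_{p_0}$. Discard an edge if its ends have the same label, or if one end has more than $(1-\eps)mqD$ neighbors with the label of the other end. By Fact~\ref{fact:ch} and $p_0>N$, this has probability $O(\eps)$. The remaining pieces are bipartite and satisfy the degree bound of Claim~\ref{clm:bip}. Color them by that claim and combine the colorings by Lemma~\ref{lem:prime}.
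\end{proof}

In a proper partial coloring, let $\alpha(v)$ denote the vertex joined to $v$ by an edge of color $\alpha$, if there is one. To color the leftover edges cheaply we need more than a bound on their degrees, since a new color can form a cycle with an old one.

\begin{clm}\label{clm:partial}
For some $\rho_0$ with $13\eps\le\rho_0=O(\eps)$, the graph $G$ has a good coloring $c$ with at most $(1+5\eps)\Delta$ colors whose set $F$ of uncolored edges satisfies:
\begin{enumerate}
\item[(a)] every vertex $v$ is incident with at most $\rho_0\Delta$ edges of $F$;
\item[(b)] for every edge $uv$ of $G$, at most $\rho_0\Delta$ colors $\alpha$ have $\alpha(u)\alpha(v)\in F$;
\item[(c)] for every color $\alpha$ and all vertices $u,v$, there are at most $\rho_0^2\Delta$ paths $u,z,z',v$ with $uz,z'v\in F$ and $c(zz')=\alpha$.
\end{enumerate}
\end{clm}
\begin{proof}
First fix labels $x_v\in\Z_p$ such that each vertex has at most $(1+\eps)\Delta/p$ neighbors with each label. They exist by Fact~\ref{fact:lll}(i): for random labels, each of these conditions fails with negligible probability and shares variables with at most $p\Delta^2$ conditions. By \eqref{eq:par}, Claim~\ref{clm:gen} applies to every piece, including the pieces $\{x,x\}$. Color the pieces independently, using palettes $S_a$ of size $Q$ as in Lemma~\ref{lem:prime}. We obtain a good coloring with at most $pQ\le(1+5\eps)\Delta$ colors. Each edge is uncolored with probability at most $\eps'$, where $\eps\le\eps'=O(\eps)$.

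We write each count in (a)--(c) as a sum of $p$ terms with values in $[0,Q]$.

In (a), group the edges by the label of their other end. The terms are independent and have mean at most $\eps'Q$.

In (b), group the colors by their palette $S_a$, and set aside the terms with $a\in\{2x_u,x_u+x_v,2x_v\}$. For any other $a$ and $\alpha\in S_a$, the vertices $\alpha(u)$ and $\alpha(v)$ are determined by the colorings of the pieces $\{x_u,a-x_u\}$ and $\{x_v,a-x_v\}$. An edge joining them lies in the piece $\{a-x_u,a-x_v\}$, which differs from both. So the term has mean at most $\eps'Q$. Two such terms $a\ne a'$ involve a common piece only if $a'=a\pm(x_u-x_v)$.

In (c), let $\alpha\in S_a$ and group the paths by the label $x$ of $z$. Set aside the at most five terms in which $x$ or $a-x$ lies in $\{x_u,x_v\}$, or $x=a-x$. For any other $x$, the three edges lie in the three distinct pieces $\{x_u,x\}$, $\{x,a-x\}$ and $\{a-x,x_v\}$. Conditioning on the middle piece shows that the term has mean at most $\eps'^2Q$. Two such terms $x\ne x'$ involve a common piece only if $x'=a-x$.

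In every case, the terms not set aside can be split into three families, each consisting of mutually independent terms. By Fact~\ref{fact:ch}, the sum of a family exceeds $2\eps'pQ$ (in case (c), $2\eps'^2pQ$) with probability at most $\exp(-\eps^2p/4)$. The terms set aside contribute at most $5Q\le\eps^2\Delta$. So with $\rho_0=13\eps'$, each condition fails with probability at most $3\exp(-N^{7.25}/4)$.

In (c) only vertices at distance at most $3$ matter. Thus each vertex is named in $\Delta^{O(1)}$ conditions, and each of these depends only on sources within distance $O(N^7\ln N)$ of it. A condition therefore shares variables with at most $\exp(O(N^7\ln^2N))$ conditions, and Fact~\ref{fact:lll}(i) applies.
\end{proof}

\subsection*{Step 4: Completing the coloring}

Take $c$ and $F$ from Claim~\ref{clm:partial}, and put
\[
\rho=\delta/300,\qquad d=2\rho\Delta,\qquad \lambda=\lceil3\rho^{-1}\ln\Delta\rceil .
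\]
If $C$ is large enough, then $\rho\ge\rho_0$, and so $\lambda\le L$. Take $n=\lceil100d\rceil$ new colors. The total number of colors is at most $(1+5\eps)\Delta+n\le(1+\delta)\Delta$.

Let $r(e)=1$ for $e\in F$ and $r(e)=\rho$ for all other edges. Independently, each edge $e$ receives a uniformly random new color with probability $r(e)$, and otherwise keeps its color under $c$. Every edge is now colored. Since $r(e)\le\mathbf 1_F(e)+\rho$, properties (a)--(c) give
\begin{equation}\label{eq:sums}
\sum_{e\ni v}r(e)\le d,\qquad \sum_{\alpha}r\bigl(\alpha(u)\alpha(v)\bigr)\le d,\qquad \sum_{\substack{\text{paths }u,z,z',v\\ c(zz')=\alpha}}r(uz)\,r(z'v)\le\frac{d^2}{\Delta}.
\end{equation}
Here $uv$ is an edge in the second sum, $u,v,\alpha$ are fixed in the third, and terms that refer to nonexistent edges are omitted. We define four types of bad events.
\begin{enumerate}
\item Two given adjacent edges receive the same new color.
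\item A given even cycle, or a given path with $2\lambda$ edges, receives two new colors alternately.
\item On a given even cycle, or a given path with $2\lambda$ edges, in which every second edge has one color $\alpha$ under $c$, the remaining edges all receive the same new color. The variables of this event are these remaining edges only.
\item On a given path with $2\lambda$ edges that is fully colored and bichromatic under $c$, no edge receives a new color.
\end{enumerate}
Suppose that no bad event occurs. Then the coloring is proper and has no bichromatic path with $2\lambda$ edges. No bichromatic cycle uses a new color. A bichromatic cycle in two old colors would have more than $2L$ edges, as $c$ is good, and so would contain a bichromatic path with $2\lambda$ edges. Hence the coloring is acyclic. Since $2\lambda\le C\delta^{-1}\ln\Delta$ for large $C$, it satisfies Theorem~\ref{thm:main}.

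We apply Fact~\ref{fact:lll}(ii) with $\tau(e)=r(e)/2$, so that $x_A\le2^{|S_A|}\Pr(A)$. Fix an edge $e=uv$. We must show that the numbers $x_A$ with $e\in S_A$ add up to at most $r(e)/4$.

By \eqref{eq:sums}, events of type 1 contribute at most $4r(e)\cdot2d/n\le0.08\,r(e)$.

For a cycle of type 2 and length $2\ell$, choose the edges after $e$ one at a time; the last edge is determined. These cycles contribute at most $4^\ell r(e)(d/n)^{2\ell-2}$. The sum over $\ell\ge2$ is at most $0.01\,r(e)$.

For cycles of type 3 and length $2\ell$, we claim that the products of $r$ over the $\ell-1$ variables other than $e$ add up to at most $d^{\ell-1}$. For $\ell=2$ this is the second bound in \eqref{eq:sums}. For $\ell\ge3$, choose $\alpha$ in at most $\Delta$ ways and follow the cycle from $v$. Its edges of color $\alpha$ are forced. The first bound in \eqref{eq:sums} applies to the next $\ell-3$ variables. The third applies to the last two, which must lead to $\alpha(u)$. This gives $\Delta\cdot d^{\ell-3}\cdot d^2/\Delta=d^{\ell-1}$. So these cycles contribute at most $\sum_{\ell\ge2}2^\ell r(e)(d/n)^{\ell-1}\le0.05\,r(e)$.

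For paths, choose the position of $e$, and also $\alpha$ for type 3, and extend in both directions. Paths of types 2 and 3 contribute at most
\[
O\bigl(\lambda d\,4^{\lambda}(d/n)^{2\lambda-2}+\lambda\Delta\,2^{\lambda}(d/n)^{\lambda-1}\bigr)\,r(e)=o(r(e)),
\]
because $\lambda\ge3\ln\Delta$.

Finally, $e$ lies on $O(\lambda\Delta)$ paths of type 4. Each has $x_A=(1-\rho)^{2\lambda}\exp(\rho\lambda)\le\exp(-\rho\lambda)\le\Delta^{-3}$. Together they contribute $O(\lambda\Delta^{-2})=o(\rho)$.

The total is at most $(0.14+o(1))\,r(e)\le r(e)/4$. So with positive probability no bad event occurs, and Theorem~\ref{thm:main} is proved. \qed

\end{document}
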